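\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Q}{\mathfrak{Q}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\title{On sums and counts of eigenvalues of lattice graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
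\maketitle

\begin{abstract}
Harrell and Stubbe proved a Weyl-type upper bound for sums of the lowest Laplacian eigenvalues of a finite subgraph of the $\nu$-dimensional cubic lattice. We give the optimal form of their bound, and then pass from sums to individual eigenvalues by means of a counting principle for closed polygons in Hilbert space.

For every such subgraph, the number of eigenvalues below $\lambda$ is at least $\beta_\nu(1-O(\lambda))$ times the Weyl count, where $\beta_2=8/(3\pi)$, $\beta_3=3/4$, and so on. Bounds on sums give only the fraction $2/(\nu+2)$. The same argument shows that the Neumann eigenvalues of every bounded open set, in every dimension, are at most $1.22$ times the bound conjectured by P\'olya. In the plane it replaces Kr\"oger's constant $8\pi$ by $3\pi^2/2$.

If a subgraph of the square lattice has $n$ vertices and encloses no other lattice points, we prove that
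\[
\lambda_k\le 8\sin\frac{\pi k}{2n}\le \frac{4\pi k}{n}
\]
for each $k<n$. The constant $4\pi$ is optimal.
\end{abstract}

\section{Introduction}

A graph that can be drawn in a cubic lattice of low dimension must have many small Laplacian eigenvalues, because it inherits slowly varying functions from the lattice. This article is about how many. (Our graphs are finite and simple. Subgraphs need be neither induced nor connected.)

The model for such questions is the free membrane. P\'olya's conjecture states that the Neumann eigenvalues $0=\mu_0\le\mu_1\le\dots$ of a bounded domain $\Omega\subset\R^\nu$ satisfy
\begin{equation}\label{polya}
\mu_k\le 4\pi^2\Big(\frac{k}{\omega_\nu|\Omega|}\Big)^{2/\nu},
\end{equation}
where $\omega_\nu$ is the volume of the unit ball. It is known for tiling domains \cite{Pol,Kel}, for the disk \cite{FLPS}, and for several other families (see \cite{HJLW}). Very recently Tang and Wang proved it for simply connected planar Lipschitz domains \cite{TW2}, after treating the Dirichlet case in \cite{TW1}. For general domains Kr\"oger \cite{Kro} proved a sharp averaged version, and deduced \eqref{polya} with the extra factor $(1+\nu/2)^{2/\nu}$. Lower-order corrections have since been found, for example in \cite{HS2}, and Filonov \cite{Fil} reduced the factor for convex planar domains. We know of no better factor for arbitrary domains.

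Harrell and Stubbe \cite{HS} turned Kr\"oger's argument into an averaged variational principle. For a subgraph of the cubic lattice graph $\Q^\nu$ with $n$ vertices and $m$ edges, they obtained
\begin{equation}\label{HS}
\sum_{j=0}^{k-1}\lambda_j\le 2m\kappa\big(1-\operatorname{sinc}(\pi\kappa^{1/\nu})\big)\le\frac{\pi^2m}{3}\,\kappa^{1+2/\nu},
\qquad \kappa=\frac kn .
\end{equation}
The later lattice estimates in \cite{BL,Wan,HL} concern Dirichlet boundary conditions. To describe our results we fix some notation.

\begin{definition}
Let $G$ be a subgraph of $\Q^\nu$, whose vertex set is $\Z^\nu$ and whose edges join nearest neighbors. The \emph{graph Laplacian} $H$ of $G$ is given by
\[
\langle u,Hu\rangle=\sum_{\text{edges }[xy]}|u_x-u_y|^2 .
\]
Its eigenvalues are $0=\lambda_0\le\dots\le\lambda_{n-1}\le4\nu$, and $N(\lambda)$ is the number of them strictly below $\lambda$. The \emph{edge density} is $\rho:=m/(\nu n)\le1$. The \emph{symbol} of the lattice is
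\[
\Phi_\nu(\xi):=\sum_{\ell=1}^\nu4\sin^2\frac{\xi_\ell}{2},\qquad \xi\in\T^\nu=[-\pi,\pi]^\nu .
\]
The torus carries the Lebesgue probability measure $\sigma$, and $\Phi_\nu^*$ is the increasing rearrangement of $\Phi_\nu$ on $[0,1]$.
\end{definition}

Inner products are conjugate-linear in the first argument. We write $\ind_+$ and $\ind_-$ for the numbers of positive and negative eigenvalues of a Hermitian form.

Section~\ref{sums} gives the optimal version of \eqref{HS}, in which the right side is $\frac m\nu\int_0^\kappa\Phi_\nu^*$. This suggests the lattice form of P\'olya's conjecture,
\begin{equation}\label{conj}
\lambda_k\le\Phi_\nu^*(k/n)\qquad\text{for every subgraph of }\Q^\nu .
\end{equation}
We do not prove \eqref{conj} or \eqref{polya}, but we approach them in two ways. Theorem~\ref{all} and Corollary~\ref{domains} apply to all subgraphs and all bounded open sets, and fall short by a constant factor. In the plane that factor is $3\pi/8\approx1.18$, where Kr\"oger's is $2$. Theorem~\ref{planar} applies to subgraphs of $\Q^2$ without holes, and agrees with \eqref{conj} to leading order in $k/n$.

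\section{A sharp form of a result of Harrell and Stubbe}\label{sums}

The proof of \eqref{HS} in \cite{HS} averages plane waves over a cube of frequencies. Averaging over a sublevel set of the symbol is just as easy, and it gives the best possible bound.

\begin{proposition}\label{sharpsum}
For every subgraph of $\Q^\nu$ and $1\le k\le n$,
\begin{equation}\label{sumbound}
\sum_{j=0}^{k-1}\lambda_j\le\frac m\nu\int_0^{k/n}\Phi_\nu^*(t)\,dt .
\end{equation}
For each $\kappa\in(0,1]$, the ratio of the two sides tends to $1$ along cubic grids of increasing size with $k/n\to\kappa$.
\end{proposition}

\begin{remarks}
1. The integral in \eqref{sumbound} is the minimum of $\int_B\Phi_\nu\,d\sigma$ over sets of measure $\kappa=k/n$. The first bound in \eqref{HS} comes from taking $B$ to be a cube. It is therefore strictly weaker when $\nu\ge2$ and $k<n$.

2. Taking $B$ to be a ball shows that, for $\kappa\le2^{-\nu}\omega_\nu$,
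\[
\sum_{j=0}^{k-1}\lambda_j\le\frac{4\pi^2m}{(\nu+2)\,\omega_\nu^{2/\nu}}\,\kappa^{1+2/\nu}.
\]
This constant is optimal as $\kappa\to0$.
\end{remarks}

\begin{proof}
Let $B=\{\Phi_\nu\le\Phi_\nu^*(k/n)\}$, let $f_\xi(x)=e^{ix\cdot\xi}$, and let $\psi^{(j)}$ be orthonormal eigenvectors of $H$. By Parseval's identity the numbers $w_j=\int_B|\langle f_\xi,\psi^{(j)}\rangle|^2d\sigma$ lie in $[0,1]$. Their sum is $n\sigma(B)=k$. Hence, if $m_\ell$ edges are parallel to the $\ell$th axis,
\[
\sum_{j=0}^{k-1}\lambda_j\le\sum_{j=0}^{n-1}w_j\lambda_j=\int_B\langle f_\xi,Hf_\xi\rangle\,d\sigma=\sum_\ell m_\ell\int_B4\sin^2\frac{\xi_\ell}2\,d\sigma .
\]
Since $B$ is invariant under permutations of the coordinates, the last expression is $\frac m\nu\int_B\Phi_\nu\,d\sigma$. This proves \eqref{sumbound}.

The cubic grid with $L^\nu$ vertices has the eigenvalues $\Phi_\nu(\pi\mathbf j/L)$, $\mathbf j\in\{0,\dots,L-1\}^\nu$. As $L\to\infty$ their distribution tends to that of $\Phi_\nu$, and $m/n\to\nu$. This proves the last statement.
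\end{proof}

\section{A counting principle and consequences for individual eigenvalues}

Applying the same averaging to the set $\{\rho\Phi_\nu<\lambda\}$, and using $\lambda N(\lambda)\ge\sum_jw_j(\lambda-\lambda_j)$, gives
\begin{equation}\label{oldcount}
N(\lambda)\ge\frac n\lambda\int_{\T^\nu}(\lambda-\rho\Phi_\nu)_+\,d\sigma .
\end{equation}
For $\rho$ near $1$ and small $\lambda$, this is the fraction $2/(\nu+2)$ of the \emph{Weyl count} $(2\pi)^{-\nu}\omega_\nu n\lambda^{\nu/2}$. The loss comes from replacing a count by a sum. We shall instead count eigenvalues through the argument of a determinant, which can be read off the diagonal of a triangular matrix. This idea goes back to the theory of Volterra operators of Liv\v sic and Kre\u\i n \cite{GK}.

In the following form of it, the vectors $c_j$ should be pictured as the sides of a closed polygon. The form $\mathcal P$ compares their weighted squared lengths with the symplectic area enclosed. The function $\arccot$ takes values in $(0,\pi)$.

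\begin{theorem}\label{polygon}
Let $E_1,\dots,E_L$ be finite-dimensional subspaces of a complex Hilbert space, and let $C_j$ be a self-adjoint operator on $E_j$. For $c=(c_1,\dots,c_L)\in E_1\times\dots\times E_L$ put
\[
\mathcal P(c):=\sum_j\langle c_j,C_jc_j\rangle-2\sum_{l<j}\im\langle c_l,c_j\rangle .
\]
If $W$ is a subspace on which $\sum_jc_j=0$ and $\mathcal P\le0$, then
\[
\dim W\le\frac1\pi\sum_j\tr\arccot C_j .
\]
\end{theorem}

\begin{proof}
Define an operator $T$ on $E_1\times\dots\times E_L$ by
\[
\langle c,Tc\rangle=\sum_j\langle c_j,(C_j+i)c_j\rangle+2i\sum_{l<j}\langle c_l,c_j\rangle .
\]
It is block triangular, so its eigenvalues are those of the blocks $C_j+i$. Also
\[
\re\langle c,Tc\rangle=\mathcal P(c),\qquad \im\langle c,Tc\rangle=\Big\|\sum_jc_j\Big\|^2 .
\]
In particular the compression $T_W$ of $T$ to $W$ is self-adjoint and nonpositive.

For a matrix $M$ with positive definite imaginary part, let $\Theta(M)$ be the sum of the arguments of its eigenvalues, each taken in $(0,\pi)$. If $\im\zeta>0$, then $T+\zeta$ and $T_W+\zeta$ are such matrices. So is the Schur complement $K(\zeta)$ of $T_W+\zeta$ in $T+\zeta$, because $K(\zeta)^{-1}$ is a compression of $(T+\zeta)^{-1}$. Since $\det(T+\zeta)=\det(T_W+\zeta)\det K(\zeta)$, the continuous function
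\[
\Theta(T+\zeta)-\Theta(T_W+\zeta)-\Theta(K(\zeta))
\]
takes values in $2\pi\Z$. It tends to $0$ as $\zeta\to i\infty$, where all the arguments tend to $\pi/2$. Hence it vanishes, and $\Theta(T_W+\zeta)\le\Theta(T+\zeta)$.

Now put $\zeta=-\epsilon+i\epsilon^2$ and let $\epsilon\downarrow0$. The left side tends to $\pi\dim W$, and the right side tends to $\sum_j\tr\arccot C_j$.
\end{proof}

The first application is to a path carrying a matrix potential. The bound is linear in the potential, which is allowed to change sign. A scalar antecedent is Kre\u\i n's upper bound for the eigenvalues of a string of bounded density \cite{Kre}.

\begin{lemma}\label{chain}
Let $\lambda>0$, and let $V_1,\dots,V_L$ be Hermitian $r\times r$ matrices with $V_x\le\lambda$. Then the form
\[
q(u):=\sum_{x=1}^{L-1}\|u_{x+1}-u_x\|^2-\sum_{x=1}^L\langle u_x,V_xu_x\rangle,\qquad u_x\in\C^r,
\]
satisfies
\[
\ind_-q\ge\frac{1}{\sqrt{\lambda(\pi^2+\lambda)}}\sum_{x=1}^L\tr V_x .
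\]
\end{lemma}

\begin{proof}
Replacing $V_x$ by $V_x-\epsilon$ increases $q$, so we may assume that every $V_x$ is invertible.

\emph{Choice of a phase.} Let $\alpha=\pi/\sqrt{\lambda(\pi^2+\lambda)}$, so that $\alpha\lambda<\pi$. For $0<y<\pi/2$ we have the inequality of Becker and Stark,
\[
\tan y=\sum_{j\ \mathrm{odd}}\frac{8y}{j^2\pi^2-4y^2}\le\frac{\pi^2y}{\pi^2-4y^2}.
\]
At $y=\alpha\lambda/2$ it reads $\tan(\alpha\lambda/2)\le1/(2\alpha)$. Define
\[
\phi(v)=\alpha v\quad(0<v\le\lambda),\qquad \phi(v)=2\arctan(\alpha v/2)\quad(v<0).
\]
Then $\phi(v)$ lies in $(-\pi,\pi)$, has the sign of $v$, and satisfies
\begin{equation}\label{three}
\phi(v)\ge\alpha v,\qquad \frac\alpha2\tan\frac{\phi(v)}2\le\frac14,\qquad \frac1v-\frac14\le\frac\alpha2\cot\frac{\phi(v)}2 .
\end{equation}
For $v<0$ these are immediate. For $v>0$ the third follows from the second and the inequality $1/y-\cot y\le\tan y$ at $y=\alpha v/2$.

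\emph{Passage to edge variables.} Let $(\nabla u)_x=u_{x+1}-u_x$ and $V=\bigoplus_xV_x$. The two Schur complements of
$\left(\begin{smallmatrix}-V&\nabla^*\\ \nabla&-1\end{smallmatrix}\right)$
are $q$ and the form
\[
q^*(p)=\sum_{x=1}^L\big\langle p_x-p_{x-1},V_x^{-1}(p_x-p_{x-1})\big\rangle-\sum_{x=1}^{L-1}\|p_x\|^2,
\qquad p_0=p_L=0 .
\]
Therefore $\ind_-q+r(L-1)=\ind_+V+\ind_-q^*$. It follows that $q^*\ge0$ on a subspace $W_0$ of dimension $\ind_+V-\ind_-q$.

Write $\phi_x=\phi(V_x)$ and $p_x^\pm=p_x\pm p_{x-1}$. Since $\sum\|p_x\|^2=\frac14\sum(\|p_x^-\|^2+\|p_x^+\|^2)$, the inequalities \eqref{three} give
\begin{align*}
q^*(p)&\le\frac\alpha2\sum_x\Big(\big\langle p_x^-,\cot(\phi_x/2)\,p_x^-\big\rangle-\big\langle p_x^+,\tan(\phi_x/2)\,p_x^+\big\rangle\Big)\\
&=\alpha\sum_x\Big(\big\langle p_x-e^{i\phi_x}p_{x-1},\cot\phi_x\,(p_x-e^{i\phi_x}p_{x-1})\big\rangle+2\im\big\langle e^{i\phi_x}p_{x-1},p_x\big\rangle\Big).
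\end{align*}
The equality is checked in an eigenbasis of $\phi_x$, using $\cot\frac\phi2-\tan\frac\phi2=2\cot\phi$ and $\cot\frac\phi2+\tan\frac\phi2=2/\sin\phi$.

\emph{The polygon.} Put $R_0=I$, $R_x=R_{x-1}e^{-i\phi_x}$ and $c_x=R_xp_x-R_{x-1}p_{x-1}$. The map $p\mapsto c$ is injective, and $\sum_xc_x=0$. The last display says that $q^*(p)\le-\alpha\mathcal P(c)$, with $C_x=-R_x(\cot\phi_x)R_x^*$. Now $\arccot(-\cot\phi)$ equals $\pi-\phi$ for $\phi>0$ and $-\phi$ for $\phi<0$. Applying Theorem~\ref{polygon} to the image of $W_0$ gives
\[
\ind_+V-\ind_-q\le\ind_+V-\frac1\pi\sum_x\tr\phi_x .
\]
The first inequality in \eqref{three} completes the proof.
\end{proof}

We now count along one axis of the lattice with Lemma~\ref{chain}, and average over plane waves in the remaining directions only. Treating transverse variables as a matrix potential is a device of Laptev and Weidl \cite{LW}.

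\begin{theorem}\label{all}
For every subgraph of $\Q^\nu$, $\nu\ge2$, and every $\lambda>0$,
\begin{equation}\label{newcount}
N(\lambda)\ge\frac{n}{\sqrt{\lambda(\pi^2+\lambda)}}\int_{\T^{\nu-1}}(\lambda-\rho\,\Phi_{\nu-1})_+\,d\sigma .
\end{equation}
In particular, for $0<\lambda\le\pi^2$,
\begin{equation}\label{explicit}
N(\lambda)\ge\frac{\beta_\nu}{\sqrt{1+\lambda/\pi^2}}\cdot\frac{\omega_\nu\,n\,\lambda^{\nu/2}}{(2\pi)^\nu},
\qquad \beta_\nu:=\frac{4\,\omega_{\nu-1}}{(\nu+1)\,\omega_\nu}.
\end{equation}
\end{theorem}

\begin{remarks}
1. The first values of $\beta_\nu$ are $\beta_2=8/(3\pi)\approx0.849$, $\beta_3=3/4$ and $\beta_4=32/(15\pi)\approx0.679$. The corresponding fractions in \eqref{oldcount} are $1/2$, $2/5$ and $1/3$. In every dimension $\beta_\nu>2/(\nu+1)$, because $\omega_\nu<2\omega_{\nu-1}$. No fraction larger than $1$ is possible, as cubic grids show. The gain over \eqref{oldcount} is at the lower end of the spectrum.

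2. If $\nu=2$, all eigenvalues are at most $8<\pi^2$. Since $N(\lambda_k)\le k$, inequality \eqref{explicit} gives, for every subgraph of the square lattice,
\[
\lambda_k\le\frac{3\pi^2}{2}\,\kappa\Big(1+\frac{3\kappa}2\Big),\qquad\kappa=\frac kn .
\]

3. Like \eqref{HS}, these inequalities are necessary conditions for a graph to embed in $\Q^\nu$.
\end{remarks}

\begin{proof}
Number the axes so that the first carries the most edges. The number $m'$ of the other edges then satisfies $m'/(\nu-1)\le m/\nu=\rho n$. After a translation, $G$ lies in $\{1,\dots,L\}\times\{1,\dots,M\}^{\nu-1}$, where $M$ may be taken as large as we wish. Let $G_x$ be the slice of $G$ with first coordinate $x$.

Let $\mathcal B\subset\ell^2(\{1,\dots,M\}^{\nu-1})$ be spanned by the orthonormal functions $M^{(1-\nu)/2}e^{i\eta\cdot y}$ for which $\eta\in\frac{2\pi}M\Z^{\nu-1}/2\pi\Z^{\nu-1}$ and $\rho\Phi_{\nu-1}(\eta)<\lambda$. Define $V_x$ on $\mathcal B$ by
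\[
\langle g,V_xg\rangle=\lambda\sum_{y\in G_x}|g_y|^2-\sum_{\text{edges }[yy']\text{ of }G_x}|g_y-g_{y'}|^2 .
\]
Then $V_x\le\lambda$. If $u_1,\dots,u_L\in\mathcal B$, and $\tilde u$ is the restriction of $u_x(y)$ to $G$, then
\[
\langle\tilde u,(H-\lambda)\tilde u\rangle\le q(u),
\]
because $q$ includes all edges of the box in the first direction, whether or not they belong to $G$. So restriction is injective on any subspace where $q$ is negative definite, and $N(\lambda)\ge\ind_-q$.

The chosen set of frequencies is invariant under permutations of the coordinates. Summing over it,
\[
\sum_x\tr V_x=M^{1-\nu}\sum_\eta\Big(\lambda n-\frac{m'}{\nu-1}\Phi_{\nu-1}(\eta)\Big)\ge nM^{1-\nu}\sum_\eta\big(\lambda-\rho\Phi_{\nu-1}(\eta)\big).
\]
Apply Lemma~\ref{chain} and let $M\to\infty$ to obtain \eqref{newcount}. Inequality \eqref{explicit} follows from $\rho\Phi_{\nu-1}(\eta)\le|\eta|^2$ and
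\begin{equation}\label{ball}
\int_{\R^{\nu-1}}(\lambda-|\eta|^2)_+\,d\eta=\frac{2\,\omega_{\nu-1}}{\nu+1}\,\lambda^{(\nu+1)/2},
\end{equation}
since for $\lambda\le\pi^2$ this integrand is supported in $[-\pi,\pi]^{\nu-1}$.
\end{proof}

The argument carries over to membranes with no assumption on the boundary or the topology. For a general open set, the $\mu_k$ are understood as min-max values on $H^1(\Omega)$.

\begin{corollary}\label{domains}
For every nonempty bounded open set $\Omega\subset\R^\nu$, $\nu\ge2$, and every $k\ge1$,
\[
\mu_k\le\beta_\nu^{-2/\nu}\cdot4\pi^2\Big(\frac{k}{\omega_\nu|\Omega|}\Big)^{2/\nu},
\]
and $\beta_\nu^{-2/\nu}<1.22$. In the plane, $\mu_k\le\frac{3\pi^2}2\,k/|\Omega|$.
\end{corollary}

\begin{proof}
Fix $\lambda>0$ and place $\Omega$ in $(0,\ell)\times(0,M)^{\nu-1}$, with slices $\Omega_x$. Let $\mathcal B$ be spanned by the functions $M^{(1-\nu)/2}e^{i\eta\cdot y}$ with $\eta\in\frac{2\pi}M\Z^{\nu-1}$ and $|\eta|^2<\lambda$. Define $V(x)$ on $\mathcal B$ by
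\[
\langle g,V(x)g\rangle=\int_{\Omega_x}\big(\lambda|g|^2-|\nabla g|^2\big)\,dy .
\]
Then $-\lambda\le V(x)\le\lambda$ and $\int_0^\ell\tr V\,dx=|\Omega|M^{1-\nu}\sum_\eta(\lambda-|\eta|^2)$. For Lipschitz $u:[0,\ell]\to\mathcal B$,
\begin{equation}\label{dominate}
\int_\Omega\big(|\nabla u|^2-\lambda|u|^2\big)\le\int_0^\ell\big(\|u'\|^2-\langle u,Vu\rangle\big)\,dx .
\end{equation}

Fix $\epsilon>0$ and divide $(0,\ell)$ into intervals $I_j$ of equal length $\delta$. Apply Lemma~\ref{chain} to the matrices $V_j=\delta\int_{I_j}(V-\epsilon)\,dx$, with $\delta^2\lambda$ in place of $\lambda$. It gives a subspace on which $q$ is negative definite, of dimension at least
\[
\frac{1}{\sqrt{\lambda(\pi^2+\delta^2\lambda)}}\int_0^\ell\tr(V-\epsilon)\,dx .
\]
Take a nonzero vector $(u_j)$ in this subspace. Let $\bar u$ be the step function equal to $u_j$ on $I_j$. Let $u$ be the piecewise linear function equal to $u_j$ at the midpoint of $I_j$, and constant on the two outer half-intervals. With norms in $L^2((0,\ell);\mathcal B)$, the inequality $q<0$ reads
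\[
\|u'\|^2<\int_0^\ell\langle\bar u,V\bar u\rangle\,dx-\epsilon\|\bar u\|^2 .
\]
In particular $\|u-\bar u\|\le\delta\|u'\|\le\delta\sqrt\lambda\,\|\bar u\|$. Replacing $\bar u$ by $u$ thus changes the integral by at most $\lambda(2\delta\sqrt\lambda+\delta^2\lambda)\|\bar u\|^2$, which is less than $\epsilon\|\bar u\|^2$ for small $\delta$. Hence both sides of \eqref{dominate} are negative.

Let $\delta\to0$, then $\epsilon\to0$, then $M\to\infty$, and use \eqref{ball}. We find that
\[
\#\{j:\mu_j<\lambda\}\ge\beta_\nu(2\pi)^{-\nu}\omega_\nu|\Omega|\lambda^{\nu/2}.
\]
Taking $\lambda=\mu_k$ proves the bound, which is trivial if $\mu_k=0$.

Finally, $\beta_\nu>1.22^{-\nu/2}$ for $\nu=2,3,4$ by the values listed above. The same follows for all $\nu$, because $\beta_{\nu+2}/\beta_\nu=(\nu+2)/(\nu+3)>1/1.22$ for $\nu\ge3$.
\end{proof}

\section{A P\'olya-type inequality for subgraphs of the square lattice}

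For planar lattice graphs without holes, Theorem~\ref{polygon} yields the sharp constant. Tang and Wang \cite{TW1,TW2} introduced the idea of transporting vectors of $\ell^2$ around the boundary of a domain by means of a shift operator, whose self-commutator measures the enclosed area. We use a discrete transport of this kind. Theorem~\ref{polygon} takes the place of their analysis of eigenphase crossings and of the Dirichlet-to-Neumann map.

\begin{theorem}\label{planar}
Let $G$ be a subgraph of $\Q^2$, and let $h$ be the number of lattice points that are enclosed by a cycle of $G$ but are not vertices of $G$. Then for $0\le k<n$,
\[
\lambda_k\le8\sin\Big(\frac\pi2\cdot\frac{k+h}{n+h}\Big).
\]
In particular, if $h=0$ then $\lambda_k\le8\sin(\pi k/2n)\le4\pi k/n$.
\end{theorem}

\begin{remarks}
1. The linear bound $4\pi k/n$ is the counterpart for graphs of the theorem in \cite{TW2}. The sine is strictly smaller for $k\ge1$. Square grids show that its slope $4\pi$ at $k/n=0$ and its value $8$ at $k/n=1$ are both optimal.

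2. Since $\Phi_2^*(\kappa)=4\pi\kappa-\pi^2\kappa^2+O(\kappa^3)$, the case $h=0$ falls short of \eqref{conj} at order $\kappa^2$. When $h$ is large, as for the boundary cycle of a large square, Theorem~\ref{all} is the more useful bound.
\end{remarks}

Let $Q_x$ be the unit square centered at $x\in\Z^2$. We consider walks along the sides of these squares. A side is \emph{free} if no edge of $G$ crosses it. Two walks are \emph{equivalent} if they differ by inserting and deleting backtracks $ss^{-1}$. We write $\partial_x$ for the counterclockwise circuit of $Q_x$ starting at its lower left corner. The next statement is a case of van Kampen's lemma.

\begin{lemma}\label{lasso}
Suppose that $G$ is connected and all its bounded faces are unit squares. Then there are an ordering $x_1,\dots,x_n$ of the vertices, and walks $\gamma_j$ from a common corner to the lower left corner of $Q_{x_j}$, such that
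\[
\Gamma=(\gamma_1\partial_{x_1}\gamma_1^{-1})\cdots(\gamma_n\partial_{x_n}\gamma_n^{-1})
\]
is equivalent to a walk along free sides.
\end{lemma}

\begin{proof}
Glue the squares $Q_x$, $x\in G$, along the sides crossed by edges of $G$. We show by induction on $m$ that the oriented boundary of the resulting surface is a single closed walk $b_G$, equivalent to a product of the stated form. Moving the starting point of $b_G$ only conjugates all the factors. The case of one vertex is trivial.

Suppose that $G$ is a tree with a leaf $x$. Write $b_{G-x}=\gamma s\gamma'$, where $s$ is the side along which $Q_x$ is attached. Then $b_G=\gamma s'\gamma'$, where $s'$ consists of the other three sides of $Q_x$. This is equivalent to $\gamma(s's^{-1})\gamma^{-1}b_{G-x}$, and $s's^{-1}$ is a counterclockwise circuit of $Q_x$. Extending $\gamma$ to the lower left corner gives the required form.

If $G$ has a cycle, choose an edge $e$ separating a bounded face from the unbounded one. Then $G-e$ has the same vertices and satisfies the hypotheses. The other three edges of that face remain, so $b_{G-e}$ runs along the side crossing $e$ to the center of the face and immediately back. Gluing along this side deletes the backtrack and produces $b_G$.
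\end{proof}

\textbf{The transport.} Let $e_0,e_1,\dots$ be the standard basis of $\ell^2(\mathbb N_0)$. Define a weighted shift by $Se_0=\sqrt2\,e_1$ and $Se_j=e_{j+1}$ for $j\ge1$. For $t>0$ let
\begin{equation}\label{XY}
X=\frac t2(S+S^*),\qquad Y=\frac t{2i}(S-S^*),\qquad\text{so that}\quad [X,Y]=\diag\Big(-it^2,\frac{it^2}2,0,0,\dots\Big).
\end{equation}
For an oriented side $s$ pointing east, north, west or south, let $X_s$ be $X$, $Y$, $-X$ or $-Y$, respectively.

Suppose that a complex number $p_s$ is given for each oriented side, with $p_{s^{-1}}=-p_s$. A \emph{lift} of a walk is a sequence of vectors in $\ell^2$, one for each successive corner, such that the vectors $z_-$ and $z_+$ before and after a step $s$ satisfy
\begin{equation}\label{step}
z_+-z_-=iX_s(z_++z_-)+2p_se_0 .
\end{equation}
A lift is determined by its initial vector. Its \emph{action} is
\[
\mathcal A(z):=\sum_{\text{steps}}\im\langle z_++z_-,p_se_0\rangle .
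\]
Reversing a lift gives a lift with the opposite action. Hence equivalent walks, lifted from the same vector, have the same final vector and the same action.

The difference $\delta=z-z'$ of two lifts of one walk satisfies \eqref{step} with $p_s=0$. It therefore evolves by the unitary operators $(1-iX_s)^{-1}(1+iX_s)$. At each step,
\begin{align*}
\langle\delta_+,z_+\rangle-\langle\delta_-,z_-\rangle
&=\tfrac12\langle\delta_++\delta_-,z_+-z_-\rangle+\tfrac12\langle\delta_+-\delta_-,z_++z_-\rangle\\
&=\langle\delta_++\delta_-,p_se_0\rangle .
\end{align*}
Summing imaginary parts, and using $\im\langle\delta,z\rangle=\im\langle z,z'\rangle$, we get
\begin{equation}\label{difference}
\mathcal A(z)-\mathcal A(z')=\im\langle z,z'\rangle\Big|_{\text{start}}^{\text{end}} .
\end{equation}

Around a circuit $\partial_x$, the difference of two lifts is multiplied by
\begin{equation}\label{U}
U:=U_2^{-1}U_1^{-1}U_2U_1,\qquad U_1=\frac{1+iX}{1-iX},\quad U_2=\frac{1+iY}{1-iY}.
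\end{equation}
Define $\theta\in(0,1)$ and $\lambda\in(0,8)$ by
\begin{equation}\label{param}
\theta=\frac4\pi\arctan\sqrt{1+t^2}-1,\qquad\lambda=\frac{8t^2}{2+t^2}=8\sin\frac{\pi\theta}2 .
\end{equation}
In Appendix~\ref{app} we show that $U-I$ has rank two, and that the two eigenvalues $e^{i\phi_1},e^{i\phi_2}$ of $U$ different from $1$, with $0<\phi_1,\phi_2<2\pi$, satisfy
\begin{equation}\label{phases}
\phi_1+\phi_2=2\pi(1-\theta).
\end{equation}

\begin{lemma}\label{cell}
The circuit $\partial_x$ has a lift $f$ that ends at its initial vector and satisfies
\[
\mathcal A(f)\ge\frac4\lambda\Big|\sum_{s\in\partial_x}p_s\Big|^2-2\sum_{s\in\partial_x}|p_s|^2 .
\]
\end{lemma}

\begin{proof}
Write $\sigma_0\pm\sigma_1$ for the values of $p$ on the top and bottom sides, oriented east. Write $\tau_0\pm\tau_1$ for its values on the right and left sides, oriented north. Then $D:=\sum_{s\in\partial_x}p_s=2(\tau_1-\sigma_1)$.

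At the corner $x+\frac12(\epsilon,\epsilon')$, where $\epsilon,\epsilon'=\pm1$, put $f=a+\epsilon b+\epsilon'b'+\epsilon\epsilon'd$. The four equations \eqref{step} become
\[
b=iXa+\sigma_0e_0,\qquad b'=iYa+\tau_0e_0,\qquad d=iXb'+\sigma_1e_0=iYb+\tau_1e_0 .
\]
The two expressions for $d$ agree exactly when
\[
[X,Y]a=(\sigma_1-\tau_1)e_0+\frac t{\sqrt2}(i\tau_0-\sigma_0)e_1 .
\]
By \eqref{XY}, a solution is
\[
a=-\frac{iD}{2t^2}\,e_0+\frac{\sqrt2}t(\tau_0+i\sigma_0)\,e_1 .
\]
The $e_0$-components of $a$, $b$, $b'$ are then $a_0=-iD/(2t^2)$, $b_0=i\tau_0$ and $b_0'=-i\sigma_0$. Therefore
\[
\mathcal A(f)=2\im\big(\overline{a_0}\,D+2\,\overline{b_0}\,\tau_0-2\,\overline{b_0'}\,\sigma_0\big)=\frac{|D|^2}{t^2}-4|\sigma_0|^2-4|\tau_0|^2 .
\]
The claim follows from the three relations
\[
\sum_{s\in\partial_x}|p_s|^2=2\big(|\sigma_0|^2+|\sigma_1|^2+|\tau_0|^2+|\tau_1|^2\big),\qquad |D|^2\le8\big(|\sigma_1|^2+|\tau_1|^2\big),
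\]
and $t^{-2}+\frac12=4/\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{planar}]
Add the $h$ enclosed points to $G$ as isolated vertices. This increases the index of each eigenvalue by $h$. Then add all lattice edges lying in bounded faces, which does not decrease any eigenvalue. In the resulting graph every bounded face is a unit square. It thus suffices to show, for graphs of this kind and with the notation \eqref{param}, that
\begin{equation}\label{goal}
\#\{j:\lambda_j>\lambda\}\le(1-\theta)\,n .
\end{equation}
Indeed, \eqref{goal} gives $\lambda_k\le8\sin(\pi\theta/2)$ for every $\theta\in(k/n,1)$. Both sides of \eqref{goal} are additive over components, so we may assume that $G$ is connected.

Given a function $u$ on $G$, put $p_s=u_x-u_y$ if $s$ crosses an edge $[xy]$ with $x$ on its left, and $p_s=0$ if $s$ is free. Then $\sum_{s\in\partial_x}p_s=(Hu)_x$. Take the walk $\Gamma$ of Lemma~\ref{lasso}, and let $\mathcal A_j$ be the action of the closed lift of $\partial_{x_j}$ given by Lemma~\ref{cell}. Each edge crosses the boundaries of two squares, so
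\begin{equation}\label{lower}
\sum_j\mathcal A_j\ge\frac4\lambda\|Hu\|^2-4\langle u,Hu\rangle .
\end{equation}

Lift $\Gamma$ starting from $z_0=0$, and let $z_j$ be the vector reached after the $j$th factor. These vectors depend linearly on $u$. Since $\Gamma$ is equivalent to a walk along free sides, $z_n=0$ and the total action is zero.

Within the $j$th factor, let $y_j$ and $y_j'$ be the vectors at the beginning and end of $\partial_{x_j}$. Let $f_j$ be the initial vector of the closed lift, and put $w_j=y_j-f_j$. Then $y_j'-f_j=Uw_j$. The outward trip and the reversed return trip are two lifts of $\gamma_j$, one from $z_{j-1}$ to $y_j$ and one from $z_j$ to $y_j'$. Hence
\[
c_j:=z_j-z_{j-1}=R_j(U-I)w_j,
\]
where $R_j$ is a unitary operator depending only on $\gamma_j$. Applying \eqref{difference} to $\gamma_j$ and to $\partial_{x_j}$, we find that the action of the $j$th factor is
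\begin{multline*}
\im\langle y_j,y_j'\rangle-\im\langle z_{j-1},z_j\rangle+\mathcal A_j+\im\langle y_j',f_j\rangle-\im\langle y_j,f_j\rangle\\
=\mathcal A_j+\im\langle w_j,Uw_j\rangle-\im\langle z_{j-1},z_j\rangle .
\end{multline*}

Let $E_j$ be the range of $R_j(U-I)$. Since $2\sin\phi=|e^{i\phi}-1|^2\cot(\phi/2)$, we have $2\im\langle w_j,Uw_j\rangle=\langle c_j,C_jc_j\rangle$. Here $C_j$ is a self-adjoint operator on $E_j$, independent of $u$, with eigenvalues $\cot(\phi_1/2)$ and $\cot(\phi_2/2)$. Also $\im\langle z_{j-1},z_j\rangle=\sum_{l<j}\im\langle c_l,c_j\rangle$. The vanishing of the final vector and of the total action therefore says that
\[
\sum_jc_j=0,\qquad\mathcal P(c)=-2\sum_j\mathcal A_j .
\]

Let $u\ne0$ lie in the span of the eigenvectors of $H$ with eigenvalues above $\lambda$. Then $\mathcal P(c)<0$ by \eqref{lower}. In particular the linear map $u\mapsto c$ is injective on this span. By Theorem~\ref{polygon} and \eqref{phases}, its dimension is at most $n(\phi_1+\phi_2)/(2\pi)=(1-\theta)n$. This is \eqref{goal}.
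\end{proof}

\appendix
\section{Spectral analysis of the operator $U$}\label{app}

We prove \eqref{phases}. Put $K_1=(1-iX)^{-1}$ and $K_2=(1-iY)^{-1}$, so that $U_j=2K_j-I$. From \eqref{U},
\[
U-I=U_2^{-1}U_1^{-1}[U_2,U_1]=4\,U_2^{-1}U_1^{-1}K_1K_2\,[X,Y]\,K_2K_1 .
\]
By \eqref{XY} this has rank exactly two for every $t>0$. Hence $\phi_1+\phi_2$ is a continuous function of $t$. As $t\to0$,
\[
U-I=\diag(-4it^2,2it^2,0,\dots)+O(t^3).
\]
So one phase tends to $2\pi$ and the other to $0$, while $\theta\to0$. It remains only to show that $\det U=e^{-2\pi i\theta}$.

We use two classical results of Pincus and of Helton and Howe \cite{HH}.
\begin{enumerate}
\item[(a)] If $A$ and $B$ are bounded operators and $[A,B]$ is of trace class, then
\[
\det(e^Ae^Be^{-A}e^{-B})=e^{\tr[A,B]}.
\]
\item[(b)] Let $T_a$ be the Toeplitz operator on $\ell^2(\mathbb N_0)$ with symbol $a$, where $T_{e^{i\vartheta}}$ is the forward shift. For smooth $2\pi$-periodic $a$ and $b$, the commutator $[T_a,T_b]$ is of trace class, and
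\[
\tr[T_a,T_b]=\frac1{2\pi i}\int_0^{2\pi}a\,db .
\]
\end{enumerate}

The operator $X$ differs from $T_{t\cos\vartheta}$ by an operator of finite rank. For $\zeta$ outside the spectra of both, $(\zeta-X)^{-1}-T_{1/(\zeta-t\cos\vartheta)}$ is therefore of trace class and depends continuously on $\zeta$ in the trace norm. A contour integral in the strip $|\im\zeta|<1$ shows that $\arctan X-T_{\arctan(t\cos\vartheta)}$ is of trace class. The same holds for $Y$, with the sine in place of the cosine. Such perturbations do not change the trace of a commutator.

Now $U=e^Ae^Be^{-A}e^{-B}$ with $A=-2i\arctan Y$ and $B=-2i\arctan X$. By (b) and Green's theorem,
\[
\tr[A,B]=4\tr[\arctan X,\arctan Y]=\frac2{\pi i}\iint_{s_1^2+s_2^2<t^2}\frac{ds_1\,ds_2}{(1+s_1^2)(1+s_2^2)} .
\]
In polar coordinates the double integral is
\[
\int_0^t\frac{4\pi r\,dr}{(2+r^2)\sqrt{1+r^2}}=4\pi\Big(\arctan\sqrt{1+t^2}-\frac\pi4\Big)=\pi^2\theta .
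\]
Thus $\tr[A,B]=-2\pi i\theta$, and (a) gives $\det U=e^{-2\pi i\theta}$.

\end{document}
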